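# Distributed Graph Sketching via Sampling, and Its Limits for Matching and Connectivity

Claude

*Autonomous unpublished manuscript*

## Abstract

The subgraph sampling primitive of Chitnis et al. finds large matchings both in dynamic graph streams and in distributed systems. In streams it is known to be optimal. We study the distributed setting, where each of the $n$ vertices sees its own edges and broadcasts a short message. Here messages need not be linear and every edge is seen twice, so streaming lower bounds do not apply. We prove the following results.

- *One round:* An $\alpha$-approximate matching requires $\Omega(n/\alpha^2)$ bits per vertex. Hence subgraph sampling is optimal among all protocols, up to logarithmic factors. An $\alpha$-approximate vertex cover takes $\Theta(n/\alpha)$ bits. Maximal matching and maximal independent set take $\Theta(n)$ bits. The best previous lower bound for these two problems was $n^{1/2-o(1)}$.
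- *Several rounds:* With polylogarithmic messages, $O(\sqrt{\log n})$ rounds suffice for a constant approximation to maximum matching and a $(2+\epsilon)$-approximation to minimum vertex cover. This beats the $\Omega(\log n/\log\log n)$ lower bound for matching that holds when each edge is seen by only one endpoint.
- *Connectivity:* Every deterministic one-round protocol for connectivity requires $\Omega((n/\log n)^{1/3})$ bits per vertex. The best previous lower bound was $\Omega(\log^3 n)$, which randomized sketches attain. Thus randomness gives an exponential saving for the founding problem of graph sketching.

## 1 Introduction

Ahn, Guha, and McGregor [1] showed that connectivity can be decided from a random sketch of $O(\log^3 n)$ bits per vertex, each computed from the edges at that vertex. Sketches of this kind are now the standard tool for two models. In a *dynamic graph stream*, they are maintained as edges are inserted and deleted. In the *distributed sketching* model, each vertex broadcasts its own sketch and the answer is computed from the broadcasts. With several rounds of communication, the second model is also called the broadcast congested clique.

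Chitnis et al. [12] brought matching into this framework. Their primitive colors the vertices at random and samples one edge from each color class or pair of classes. It finds a maximum matching of size at most $k$ in $\tilde O(k^2)$ space, and an $\alpha$-approximate matching in $\tilde O(n^2/\alpha^3)$ space. Both bounds are optimal for streams [7, 12, 15].

They also observed that the primitive suits distributed systems, where much less is known about its optimality. A vertex may apply any function to its neighborhood, and the two endpoints of an edge can arrange for their contributions to cancel. The second feature is what makes the connectivity sketch work. It also defeats the usual communication arguments, in which the players hold disjoint inputs.

**Our Results and Related Work.** We ask three questions about the distributed model. Can any one-round protocol beat sampling? How much do further rounds help? Is the randomness in graph sketches necessary? Our basic lower bound technique appears in Section 2.

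**Matchings, Covers and Independent Sets in One Round.** Assadi, Kol, and Oshman [8] proved that maximal matching and maximal independent set (MIS) need $n^{1/2-o(1)}$ bits per vertex. This left a quadratic gap to the trivial protocol, in which each vertex sends its whole neighborhood. We close the gap by proving that both problems need $\Omega(n)$ bits. In Section 3.1 we also determine the cost of approximating matching and vertex cover to within a factor $\alpha$.

Our hard graphs are adapted from the streaming lower bounds for matching and vertex cover [15] and for MIS [5, 13]. The new ingredient is a simulation that makes them hard even though edges are shared.

**Matchings and Covers in Several Rounds.** Suppose messages have polylogarithmic length. If only one side of a bipartite graph speaks, a constant approximation to matching can be found in $O(\log n)$ rounds [16]. Braverman and Oshman [11], improving on Alon et al. [2], showed that this setting requires $\Omega(\log n/\log\log n)$ rounds.

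When both sides speak, Assadi, Kol, and Zhang [9] proved a lower bound of $\Omega(\log\log n)$ rounds. The $O(\log\log n)$-round algorithms for MapReduce [17] and for streams [4] concentrate their communication on a few sampled vertices, so they do not respect a per-vertex bound. To our knowledge, all previous protocols that do respect it take nearly logarithmically many rounds.

In Section 3.2 we give an $O(\sqrt{\log n})$-round protocol. So the bound of [11] does not extend to shared edges. We simulate a standard peeling process by sampling, as in [14, 17, 20]. Phases of about $\sqrt{\log n}$ steps also appear in low-memory MapReduce algorithms [18], which gather whole neighborhoods on one machine. We cannot do that, and instead use a chain of vertex samples in which denser samples report on behalf of sparser ones.

**Connectivity.** Becker et al. [10] asked in 2011 whether connectivity has a deterministic one-round protocol with short messages. With private randomness, $\tilde O(\sqrt n)$ bits suffice [19]. Nelson and Yu [22] proved an $\Omega(\log^3 n)$ lower bound for finding a spanning forest, and Yu [25] extended it to connectivity. These bounds hold for randomized protocols, and to our knowledge nothing stronger was known for deterministic ones. Robinson and Tan [24] recently proved a deterministic $\Omega(k)$ bound for $k$-edge connectivity, for super-constant $k=O(\sqrt n)$.

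In Section 4 we prove a polynomial lower bound for connectivity itself. As in [22, 24, 25], many vertices have edges into a small shared set whose messages are too short to describe them all. We use robust sunflowers [3] to hide these edges from their other endpoints.

**Recent Work and Remaining Gaps.** Recent progress on matching in streams includes the optimality of the greedy algorithm [6] and better space bounds for graphs of bounded arboricity [21]. Neither result bears on the distributed model.

Our one-round bounds for matching, vertex cover and MIS are tight, up to logarithmic factors in the case of approximate matching. The other two results are not known to be tight. The round complexity of approximate matching lies between $\Omega(\log\log n)$ and $O(\sqrt{\log n})$. The deterministic message size for connectivity lies between roughly $n^{1/3}$ and $n$.

## 2 Basic Lower Bound Technique

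**The Model.** The input is a simple graph $G$ on $V=[n]$. Each vertex knows $n$, its own name, and the names of its neighbors. In each round, every vertex writes $s$ bits on a public blackboard, and we call $s$ the *message size*. The output is a function of the blackboard.

Randomized protocols have public coins. They must be correct with probability at least $2/3$ on every graph, and may output anything when they fail. For lower bounds, private coins can be treated as public.

We write $\mathrm{match}(G)$ and $\mathrm{vc}(G)$ for the sizes of a maximum matching and a minimum vertex cover. Logarithms are base 2 and $h$ is the binary entropy function. We assume throughout that $n$ is sufficiently large.

**Basic Approach and Intuition.** Place a uniformly random graph on a set $K$, and suppose the answer depends on one pair $e\subseteq K$. The vertices of $K$ send far fewer bits than there are pairs in $K$, so they cannot describe a typical pair. The difficulty is that the rest of the graph must single out $e$, and the vertices that see this can tailor their messages to $e$.

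We arrange that the vertices that can identify $e$ see no edge inside $K$. A vertex of $K$ learns only whether it belongs to $e$, so it can afford to send a message for each of the two possibilities.

Formally, let $K\subseteq V$ have size $m\ge2$, and let $Y$ be a graph on $V$ with no edge inside $K$. For a graph $Z$ on $K$ and a pair $e\subseteq K$, define
$$G(Z,e)=Z\cup\{f\in Y: f\cap e=\emptyset\}.$$

**Lemma 1.** *Let $K$, $Y$ and some side information $W$ have any joint distribution with $|K|=m$. Conditioned on them, let $Z$ be a uniformly random graph on $K$, and let $e$ be an independent, uniformly random pair in $K$. Let $X$ indicate whether $e\in Z$. Run a one-round protocol with message size $s$ on $G(Z,e)$. If $B$ is any function of the messages, the public coins and $(K,Y,W,e)$, then*
$$I(X;B)\le \frac{4s}{m-1}.$$

*Proof.* Let $\Pi$ denote the messages, and let $\Gamma$ consist of $K,Y,W$ and the coins. The bit $X$ is independent of $(\Gamma,e)$, so $I(X;B)\le I(X;\Pi\mid \Gamma,e)$. Fix $\Gamma$. The neighborhood of a vertex $v$ in $G(Z,e)$ is

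- $N_Z(v)$, if $v\in e$;
- $N_Z(v)\cup N_Y(v)$, if $v\in K\setminus e$;
- $N_Y(v)\setminus e$, if $v\notin K$.

Let $M$ list, for every $v\in K$, the messages that $v$ would send on the first two of these neighborhoods. Then $M$ has $2ms$ bits and depends on $Z$ but not on $e$. The third neighborhood does not depend on $Z$, so $\Pi$ is a function of $(M,e)$. The edge indicators $Z_f$ are independent, and therefore
$$I(X;\Pi\mid e)\le \binom m2^{-1}\sum_{f\in\binom K2} I(Z_f;M)\le \binom m2^{-1}I(Z;M)\le\frac{4s}{m-1}.\qquad\square$$

We will often combine the lemma with Fano's inequality: if $X$ is a uniform bit and $\Pr[B=X]\ge\gamma\ge1/2$, then $I(X;B)\ge1-h(\gamma)$.

**Motivating Application.** The lemma immediately settles the one-round complexity of MIS.

**Theorem 2.** *Every one-round protocol for maximal independent set has message size $\Omega(n)$.*

*Proof.* Take disjoint sets $K_1,\dots,K_{20}$ of size $m=\lfloor n/20\rfloor$, and leave any other vertices isolated. Independently for each $j$, put a uniformly random graph on $K_j$, choose a uniformly random pair $e_j\subseteq K_j$, and set $P_j=K_j\setminus e_j$. Join $P_j$ completely to $P_{j'}$ for all $j\ne j'$.

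A maximal independent set $J$ meets at most one of the sets $P_j$. Suppose it misses $P_i$. The vertices of $e_i$ have no neighbors outside $K_i$, so $e_i\subseteq J$ exactly when $e_i$ is not an edge.

Choose $i$ uniformly at random. Let $X$ indicate that $e_i$ is an edge, and let $B$ indicate that the output does not contain both vertices of $e_i$. Then $\Pr[B=X]\ge\frac23\cdot\frac{19}{20}>0.63$, so $I(X;B)=\Omega(1)$.

Now apply Lemma 1 with $K=K_i$ and $e=e_i$. The graph $Y$ consists of the edges of the input that avoid $K_i$, together with all pairs between $K_i$ and $\bigcup_{j\ne i}P_j$. We obtain $s=\Omega(m)$. $\square$

## 3 Matchings and Vertex Cover

### 3.1 Finding Matchings and Vertex Covers in One Round

The main theorem of this section shows that subgraph sampling is an optimal distributed sketch for matching. The upper bounds in Theorems 3 and 4 are adaptations of known algorithms, and are proved in Appendix A.

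**Theorem 3 (Matching in One Round).** *For $1\le\alpha\le\sqrt n$, every one-round protocol that finds an $\alpha$-approximate matching has message size $\Omega(n/\alpha^2)$. Message size $\tilde O(n/\alpha^2)$ suffices. In particular, maximal matching requires message size $\Omega(n)$.*

**Intuition and Preliminaries.** The hard graph has a small set $P$ with random edges to everything, and a random matching on the other vertices. Few edges of any matching touch $P$, so a good solution must contain many of the hidden pairs. Each hidden pair is protected by Lemma 1, with the other pairs serving as the graph $Y$.

*Proof of the lower bound.* Let $q=\lfloor n/3\rfloor$ and $p=\lfloor q/(6\alpha)\rfloor$. Choose uniformly random disjoint sets $P,e_1,\dots,e_q$ with $|P|=p$ and $|e_j|=2$. Let $R=\bigcup_je_j$. Include each of the following pairs in $G$ independently with probability $1/2$:

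- the pairs inside $P$;
- the pairs between $P$ and $R$;
- the pairs $e_1,\dots,e_q$.

With probability $1-o(1)$, at least $q/3$ of the $e_j$ are edges. In that case an $\alpha$-approximate matching has at least $q/(3\alpha)\ge2p$ edges. At most $p$ of them touch $P$, so at least $p$ are among the $e_j$.

If the output contains at least $p$ of the $e_j$, let $L$ be the $p$ smallest such indices. Otherwise let $L=[p]$. With probability at least $2/3-o(1)\ge0.6$, every pair indexed by $L$ is an edge.

Choose $i\in[q]$ uniformly and independently. Let $X$ indicate that $e_i$ is an edge, and let $B$ indicate that $i\in L$. Then $X$ is uniform, $\Pr[B=1]=p/q$, and $\Pr[X=1\mid B=1]\ge0.6$. Hence
$$I(X;B)\ \ge\ \Pr[B=1]\,\bigl(1-H(X\mid B=1)\bigr)\ \ge\ \frac pq\,\bigl(1-h(0.6)\bigr).$$

To apply Lemma 1, set $K=P\cup e_i$, $Z=G[K]$, $e=e_i$ and $W=(i,(e_j)_{j\ne i})$. Let $Y$ consist of the edges of $G$ that are not inside $K$, together with fresh random edges between $e_i$ and $R\setminus e_i$, each present with probability $1/2$. Then $G=G(Z,e)$.

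Given $K$ and $W$, the graph $Y$ has the same distribution for every choice of $e\subseteq K$. So, conditioned on $(K,Y,W)$, the variables $Z$ and $e$ are uniform and independent. The lemma gives $I(X;B)\le4s/(p+1)$, and therefore $s=\Omega(p^2/q)=\Omega(n/\alpha^2)$. The last claim follows because a maximal matching is a 2-approximation. $\square$

**Extensions.** The lower bound also holds for bipartite graphs. Each vertex of $G$ can simulate its two copies in the bipartite double cover, which has a matching of size $2\,\mathrm{match}(G)$. A matching $M$ in the cover projects to paths and cycles in $G$, and these contain a matching of size at least $|M|/3$.

Padding with isolated vertices gives a lower bound of $\Omega(k/\alpha^2)$ under the promise $\mathrm{match}(G)\le k$. The exact algorithm of [12] costs $\tilde O(k)$ bits per vertex, so it too is optimal up to logarithmic factors.

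**Theorem 4 (Vertex Cover in One Round).** *For $1\le\alpha\le n/12$, the optimal message size for finding an $\alpha$-approximate vertex cover in one round is $\Theta(n/\alpha)$.*

*Proof of the lower bound.* Let $m=\lfloor n/(12\alpha)\rfloor+1$. Let $K$ be a uniformly random set of $m$ vertices, and let $Y$ be a uniformly random bipartite graph between $K$ and $V\setminus K$. Take $Z,e,X$ as in Lemma 1, and put $P=K\setminus e$.

In $G=G(Z,e)$, every pair touching $P$ is an edge independently with probability $1/2$, and the only other possible edge is $e$. Thus $\alpha\cdot\mathrm{vc}(G)\le\alpha(m-1)\le n/12$.

Let $B$ indicate that the output has at most $n/12$ vertices and meets $e$. If $X=1$, then $B=1$ with probability at least $2/3$. If $X=0$, then given $G$ and $P$ the pair $e$ is uniform in $V\setminus P$, so $B=1$ with probability at most $2/11$. Hence $I(X;B)\ge1-h(2/3)$, and Lemma 1 gives $s=\Omega(m)$. $\square$

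### 3.2 Finding Matchings and Vertex Covers in Several Rounds

**Theorem 5 (Several Rounds).** *Fix $0<\epsilon\le1$ and let $1+\epsilon\le\beta\le n$. There is a protocol with message size $O(\log^4n)$ and*
$$O\Bigl(1+\sqrt{\log n/\log\beta}\Bigr)$$
*rounds that, with probability $1-1/\mathrm{poly}(n)$, finds a $2(1+\epsilon)\beta$-approximate vertex cover and a $64\beta$-approximate matching.*

Taking $\beta=1+\epsilon$ gives the $O(\sqrt{\log n})$-round result. More generally, $O(r)$ rounds give an $O(n^{1/r^2})$-approximation.

**Intuition and Preliminaries.** The usual peeling process starts every edge at weight $1/n$. It repeatedly multiplies the weights by $\beta$, freezing a vertex and its edges when their total weight reaches 1. Run directly, each step costs a round.

To run $g$ steps at once, we must estimate how many neighbors of a vertex survive each step. The survivors may be only a $\beta^{-g}$ fraction of its neighbors, so the vertex cannot afford to report enough edges.

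We therefore use a separate vertex sample for each step, each $\beta^g$ times sparser than the one before. The status of a sampled vertex is determined by its edges to earlier samples. Those edges are reported by their endpoints in the denser samples, each of which has few of them. The chain can continue until the samples are too sparse to meet a neighborhood, which happens when $\beta^{g^2}$ is about the current degree.

Set
$$\eta=\frac\epsilon{10},\qquad \theta=\frac{1+\eta}{1-\eta},\qquad T=\lceil\log_\beta 2n\rceil,\qquad \Lambda=\frac{30(T+1)\ln n}{\eta^2}.$$
Note that $\theta^2\le1+\epsilon$ and $\Lambda=O(\log^2n)$. For $0\le t\le T$, let
$$w_t=\beta^t/n,\qquad p_t=\min\{1,\Lambda w_t\}.$$
Let $\Delta_0=w_0$, and $\Delta_t=w_t-w_{t-1}$ for $t\ge1$.

We divide the steps $0,\dots,T$ into consecutive *phases*. For a phase starting at step $t_0$, let $\rho=\log_\beta(1/(\Lambda w_{t_0}))$. Its length is $g=\lfloor\sqrt\rho\rfloor$ if $\rho\ge1$, and $g=1$ otherwise. For $0\le j<g$, set
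$$\sigma_{t_0+j}=\beta^{-jg}.$$
Then $p_t\le\sigma_t$ for every $t$. This is trivial for $j=0$. For $j\ge1$ we have $\Lambda w_{t_0+j}\le\beta^{j-g^2}\le\beta^{-jg}$.

The public coins define the following objects, all independently. For each step $t$, a set $S_t$ contains each vertex with probability $\sigma_t$. For each step $t$ and ordered pair $(v,u)$, a bit $c_t(v,u)$ equals 1 with probability $p_t/\sigma_t$. We say that $v$ *sees* $u$ at step $t$ if $u\in S_t$ and $c_t(v,u)=1$. For fixed $v$ and $t$, these events are independent and have probability $p_t$.

**The Peeling Process.** Initially $A_0=V$ and all edge weights are zero. Step $t$ does the following.

1. Add $\Delta_t$ to the weight of every edge inside $A_t$. Each such edge now has weight $w_t$.
2. For $v\in A_t$, let $n_t(v)$ be the number of neighbors in $A_t$ that $v$ sees at step $t$. Set $\hat y_t(v)=\sum_{i\le t}\Delta_i\,n_i(v)/p_i$.
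3. Set $A_{t+1}=\{v\in A_t:\hat y_t(v)<1\}$.

Let $y_t(v)$ be the total weight of the edges at $v$ after step $t$, and let $x$ be the final weights. Let $C=V\setminus A_{T+1}$. The set $A_t$ depends only on the coins of earlier steps.

**Analysis.** We first show that the process gives a good solution, and then that it can be computed in few rounds. The proofs of Lemmas 6 and 9 are routine and appear in Appendix A.

**Lemma 6.** *With probability $1-1/\mathrm{poly}(n)$, for all $t$ and all $v\in A_t$,*
$$|\hat y_t(v)-y_t(v)|\le\eta\, y_t(v)+\eta.\tag{1}$$

**Lemma 7.** *If (1) holds at all steps before $t$, then $G[A_t]$ has maximum degree at most $\beta\theta/w_t$. If (1) holds at all steps, then $C$ is a vertex cover and $z=x/(\beta\theta)$ is a fractional matching of total weight $|z|\ge|C|/(2\beta\theta^2)$.*

*Proof.* By (1), a vertex that survives step $t$ has $y_t(v)<\theta$, and a vertex removed at step $t$ has $y_t(v)\ge1/\theta$.

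We have $y_0(v)\le1$. Each later step multiplies the weight of an edge by at most $\beta$. Hence every $v\in A_t$ has $y_t(v)\le\beta\theta$, and this uses (1) only at steps before $t$. The degree bound follows, because the edges inside $A_t$ have weight $w_t$.

The weights at a vertex do not change after it is removed, so $z$ is a fractional matching. An edge inside $A_{T+1}$ would have weight $w_T\ge2>\theta$, which is impossible. So $C$ is a vertex cover. Finally, $|C|/\theta\le\sum_{v\in C}y_T(v)\le2|x|$. $\square$

The next lemma is the heart of the protocol.

**Lemma 8.** *Suppose the counts $n_i(v)$ for all steps before a phase are on the blackboard. The counts for that phase can be added in two rounds with message size $O(\log^4n)$. With probability $1-1/\mathrm{poly}(n)$, this succeeds for all phases.*

*Proof.* Let the phase start at $t_0$ and have length $g$. Everyone knows $A_{t_0}$ and the estimates accumulated so far.

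*First round.* For every two steps $i<t$ of the phase, each vertex $u\in A_{t_0}\cap S_i$ lists its neighbors $v\in A_{t_0}\cap S_t$ that have $c_i(v,u)=1$.

We claim that the blackboard now determines $S_t\cap A_t$ for every step $t$ of the phase. This is clear for $t=t_0$. For a later $t$, take $v\in S_t\cap A_{t_0}$ and a step $i$ with $t_0\le i<t$. Every neighbor $u\in A_{t_0}$ that $v$ sees at step $i$ lies in $S_i$, so it has listed $v$. By induction, we know which of these neighbors belong to $A_i$. We can therefore replay steps $t_0,\dots,t-1$ for $v$ and decide whether $v\in A_t$.

*Second round.* Every vertex $v\in A_{t_0}$, sampled or not, knows its own edges and all the sets $S_t\cap A_t$. It computes and broadcasts its counts $n_t(v)$ for the steps of the phase at which $v\in A_t$. This takes $O(g\log n)$ bits.

*Message size.* Condition on the coins of earlier phases, and suppose they satisfy (1). The length of the list of $u$ for steps $i<t$ is a sum of independent indicators. By Lemma 7, its expectation is at most
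$$\frac{\beta\theta}{w_{t_0}}\cdot\sigma_t\cdot\frac{p_i}{\sigma_i}\ \le\ \frac{\beta\theta}{w_{t_0}}\cdot\beta^{-g}\cdot\Lambda w_{t_0}\beta^{g-1}\ \le\ 2\Lambda.$$
By a Chernoff bound, the list has more than $4\Lambda$ entries with probability at most $e^{-2\Lambda/3}$. We count this event as a failure and truncate the list. Each vertex sends at most $g^2=O(\log n)$ lists, for a total of $O(\log^4n)$ bits. Lemma 6 and a union bound complete the proof. $\square$

**Lemma 9.** *Suppose each vertex knows the values of a fractional matching $z$ on its edges. One round with message size $O(\log^2n)$ finds a matching of size at least $|z|/16$, with probability $1-1/\mathrm{poly}(n)$.*

*Proof of Theorem 5.* We first count the phases. Initially $\rho\le\log_\beta n$. While $\rho\ge1$, a phase decreases $\rho$ by at least $\sqrt\rho/2$, and so decreases $\sqrt\rho$ by at least $1/4$. There are thus $O(1+\sqrt{\log_\beta n})$ such phases.

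Once $\rho<1$, only $O(1+\log_\beta\Lambda)$ steps remain. This is also $O(1+\sqrt{\log_\beta n})$, because $\Lambda=O(\log^2n)$ and $\beta\ge1+\epsilon$. By Lemma 8, each phase takes two rounds.

At the end, the blackboard determines when each vertex was removed. Hence it determines $C$, and each vertex knows $z$ on its edges. By Lemma 7 and weak duality,
$$|C|\le2\beta\theta^2|z|\le2(1+\epsilon)\beta\cdot\mathrm{vc}(G).$$
Since $|C|\ge\mathrm{match}(G)$, we also have $|z|\ge\mathrm{match}(G)/(4\beta)$. Lemma 9 now gives the matching. $\square$

## 4 Connectivity and Deterministic Sketches

All known polylogarithmic sketches for connectivity are randomized. In this section we show that this is unavoidable.

**Theorem 10 (Randomness Is Necessary).** *Every deterministic one-round protocol that decides whether a graph is connected has message size $\Omega((n/\log n)^{1/3})$.*

**Intuition and Preliminaries.** We build a graph with two sides, each containing a small set of shared vertices. Each of many *active* vertices has a private set of neighbors, and also attaches to the shared set of one side.

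An active vertex must not reveal which side it attaches to. It may try to do so by naming some neighbors, or by sending a hash of its neighborhood. To defeat every such strategy, we find a sunflower among neighborhoods that produce the same message. Its core becomes the private set, and we choose one petal in each shared set. The shared vertices also see these edges, but together they send fewer bits than there are active vertices.

All the sunflowers must have petals in the same two small sets. For this we need the robust form of the sunflower lemma. A family of $k$-element sets is *$\kappa$-spread* if every nonempty set $U$ is contained in at most $\kappa^{k-|U|}$ of its members.

**Lemma 11 (Spread Lemma [3, 23]; see [26, Theorem 3]).** *There is a constant $c\ge1$ with the following property. Let $k\ge1$, let $0<\delta,\gamma\le1/2$, and let $\kappa\ge c\,\delta^{-1}\log(k/\gamma)$. Let $\mathcal L$ be a $\kappa$-spread family of at least $\kappa^k$ sets of size $k$. A random set that includes each element independently with probability $\delta$ contains a member of $\mathcal L$ with probability at least $1-\gamma$.*

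The cited statement assumes $k\ge2$. For $k=1$, the failure probability is at most $(1-\delta)^\kappa\le\gamma$.

**Finding the Sunflowers.** Fix a deterministic protocol with message size $s$. By padding the messages we may assume $s\ge2$. Write $f_v(N)$ for the message that $v$ sends when its neighborhood is $N$.

**Lemma 12.** *Suppose $512\,c\,s^3\log(20s)<n$. Then there are pairwise disjoint vertex sets*
$$\{h_1,h_2\},\quad V_1,\quad V_2,\quad A,\quad\text{and}\quad \{a_v\},\ T_v\ \text{ for each } v\in A,$$
*together with nonempty sets $S_{v,1}\subseteq V_1$ and $S_{v,2}\subseteq V_2$ for each $v\in A$, such that:*

1. *$f_v(\{a_v\}\cup T_v\cup S_{v,1})=f_v(\{a_v\}\cup T_v\cup S_{v,2})$ for every $v\in A$;*
2. *$|A|>s\,|V_1\cup V_2|$.*

*Proof.* Let $\ell=\lfloor n/(8s)\rfloor$ and $\kappa=n/(4s)$. Reserve two vertices $h_1,h_2$, a set of $\ell$ *candidates*, and a separate vertex $a_v$ for each candidate $v$. Let $Q$ be the set of remaining vertices.

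*Choosing the cores.* We process the candidates in order, giving each a core $T_v\subseteq Q$ of size less than $s$. Let $Q_v$ be $Q$ without the cores already chosen. Then
$$|Q_v|\ge n-2-2\ell-\ell s\ge n/2.$$

Classify the $s$-element sets $S\subseteq Q_v$ by the message $f_v(\{a_v\}\cup S)$. There are at least $(n/(2s))^s$ sets and at most $2^s$ messages. So some class $\mathcal F_v$ has at least $\kappa^s$ members.

Consider the sets $U$ with $|U|<s$ that are contained in at least $\kappa^{s-|U|}$ members of $\mathcal F_v$. The empty set is one of them. Let $T_v$ be an inclusion-maximal one, and define the family of petals
$$\mathcal L_v=\{S\setminus T_v:\ T_v\subseteq S\in\mathcal F_v\}.$$
Its members have size $k=s-|T_v|\ge1$, and there are at least $\kappa^k$ of them.

The family $\mathcal L_v$ is $\kappa$-spread. For $0<|U|<k$, the required bound follows from the maximality of $T_v$. A set of size $k$ is contained in at most one member, and a larger set is contained in none.

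*Choosing the shared sets.* Let $\delta=c\log(20s)/\kappa$. The hypothesis gives $\delta s<1/256$. Independently put each vertex of $Q$ in $V_1$ with probability $\delta$, in $V_2$ with probability $\delta$, and in neither otherwise.

Call a candidate $v$ *good* if each of $V_1$ and $V_2$ contains a member of $\mathcal L_v$, and $T_v$ is disjoint from $V_1\cup V_2$. By Lemma 11 with $\gamma=1/20$, a candidate fails to be good with probability at most
$$\tfrac1{20}+\tfrac1{20}+2\delta s<\tfrac18.$$

By Markov's inequality, more than half the candidates fail with probability at most $1/4$. Likewise, $|V_1\cup V_2|>4\delta n$ with probability at most $1/2$. Fix an outcome in which neither event occurs.

Let $A$ be the set of good candidates, and let $S_{v,i}$ be a member of $\mathcal L_v$ contained in $V_i$. The disjointness claims hold by construction. Property 1 holds because $T_v\cup S_{v,1}$ and $T_v\cup S_{v,2}$ both belong to $\mathcal F_v$. For Property 2,
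$$|A|\ge\frac\ell2\ge\frac n{32s}>16\,c\,s^2\log(20s)=4\delta ns\ge s\,|V_1\cup V_2|.\qquad\square$$

**Constructing the Two Graphs.**

*Proof of Theorem 10.* Suppose $512\,c\,s^3\log(20s)<n$, and apply Lemma 12. For $x,y\in\{1,2\}^A$, define a graph $G_{x,y}$ with the following edges.

- For $i=1,2$, the vertex $h_i$ is joined to every vertex of $V_i$.
- Each $v\in A$ is joined to every vertex of $\{a_v\}\cup T_v\cup S_{v,x_v}$.
- For each $v\in A$, the vertex $a_v$ is joined to $h_{y_v}$.
- Every vertex outside the sets listed in Lemma 12 is joined to $h_1$.

The neighborhoods of the vertices in $V_1\cup V_2$ depend on $x$ but not on $y$. These vertices send $s|V_1\cup V_2|<|A|$ bits in total. By the pigeonhole principle, there are $x\ne x'$ on which they send the same messages.

Compare $G_{x,x}$ with $G_{x',x}$. The vertices of $V_1\cup V_2$ send the same messages on both graphs, by the choice of $x$ and $x'$. So do the vertices of $A$, by Property 1. Every other vertex has the same neighborhood in both graphs. The protocol therefore gives the same answer on both.

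The graph $G_{x,x}$ is disconnected. Indeed, the set
$$\{h_2\}\cup V_2\cup\bigcup_{v:\,x_v=2}\bigl(\{v,a_v\}\cup T_v\bigr)$$
has no outgoing edge and does not contain $h_1$.

The graph $G_{x',x}$ is connected. Every vertex has a path to $h_1$ or to $h_2$. Moreover, take $v$ with $x'_v\ne x_v$, and take any $u\in S_{v,x'_v}$. Then
$$h_{x_v},\ a_v,\ v,\ u,\ h_{x'_v}$$
is a path between $h_1$ and $h_2$.

So the protocol errs on one of the two graphs. A correct protocol must have $512\,c\,s^3\log(20s)\ge n$, which proves the theorem. $\square$

The same graphs rule out deterministic versions of other standard sketches.

**Corollary 13.** *Deterministic one-round protocols require message size $\Omega((n/\log n)^{1/3})$ to find a spanning forest, to construct a cut or spectral sparsifier, to approximate the minimum cut within any finite factor, or to test bipartiteness.*

*Proof.* A solution to any of these problems except the last decides connectivity.

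For bipartiteness, add the edge $h_1h_2$ to both graphs above. The messages on the two graphs still agree. Each $G_{x,y}$ is bipartite, with $\{h_1,h_2\}\cup A$ as one side. In $G_{x,x}$ the new edge joins two components, so the graph stays bipartite. In $G_{x',x}$ it closes a cycle of length five. $\square$

## A Omitted Proofs

*Proof of the upper bound in Theorem 3.* We use the following theorem of Chitnis et al. [12]. Suppose $\mathrm{match}(G)\ge k$ and $1\le a\le\sqrt k$. Take $r=O(ka^{-2}\log k)$ independent random colorings with $2k/a$ colors. For each coloring and each color, sample a uniformly random edge with both endpoints of that color, if one exists. With probability $1-1/\mathrm{poly}(k)$, the sampled edges contain a matching of size at least $k/(4a)$.

For each coloring, a vertex sends the number of its neighbors that share its color, and one such neighbor chosen uniformly at random. To sample an edge of a given color, pick a vertex of that color with probability proportional to its count, and take the edge it sent. This costs $O(r\log n)$ bits per vertex.

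For $\alpha\ge8$, run this procedure $O(\log n)$ times for each $k=1,2,4,\dots,2^{\lfloor\log n\rfloor}$, with $a=\min\{\alpha/8,\sqrt k\}$. Each vertex also sends one arbitrary edge, which handles $k\le4$. The value of $k$ with $k\le\mathrm{match}(G)<2k$ yields an $\alpha$-approximation. The message size is $\tilde O(1+n/\alpha^2)$. For $\alpha<8$, each vertex sends its whole neighborhood. $\square$

*Proof of the upper bound in Theorem 4.* We follow the grouping algorithm of Dark and Konrad [15]. Split $V$ into $O(n/\alpha)$ fixed groups, each of size at most $\alpha$. Each vertex sends one bit per group, saying whether it has a neighbor there. These bits determine the quotient graph on the groups, including its loops.

The groups that meet a minimum vertex cover of $G$ form a vertex cover of the quotient. So a minimum vertex cover of the quotient has at most $\mathrm{vc}(G)$ groups. Their union is a vertex cover of $G$ of size at most $\alpha\cdot\mathrm{vc}(G)$. $\square$

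*Proof of Lemma 6.* Fix a step $t$ and condition on the coins of earlier steps, which determine $A_t$. For $v\in A_t$, let
$$D=\Delta_t\,|N(v)\cap A_t|,\qquad\hat D=\Delta_t\,n_t(v)/p_t.$$
These are the increments of $y_t(v)$ and $\hat y_t(v)$ at step $t$.

If $p_t=1$, then $\hat D=D$. Otherwise $\hat D$ has mean $D$ and is a sum of independent variables in $[0,1/\Lambda]$. Put $\lambda=\eta D+\eta/(T+1)$. The variance of $\hat D$ is at most $D/\Lambda\le\lambda/(\eta\Lambda)$, so Bernstein's inequality gives
$$\Pr\bigl[|\hat D-D|>\lambda\bigr]\le2\exp(-\eta\lambda\Lambda/3)\le2\exp\Bigl(-\frac{\eta^2\Lambda}{3(T+1)}\Bigr)=2n^{-10}.$$
Take a union bound over all $v$ and $t$. Summing the errors over at most $T+1$ steps gives (1). $\square$

*Proof of Lemma 9.* Every non-isolated vertex sends one arbitrary edge, which suffices if $|z|<1$. Assume $|z|\ge1$.

In one *trial*, each vertex independently proposes at most one incident edge, choosing $e$ with probability $z_e/4$. An edge $uv$ proposed by $u$ is *kept* if $v$ proposes nothing and no third vertex proposes an edge at $u$ or at $v$. The kept edges form a matching.

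There are three ways for a proposal to be discarded. Each has probability at most $1/4$ and is independent of the choice made by $u$. So the number $M$ of kept edges satisfies
$$\mathbb E[M]\ge2\sum_e\frac{z_e}{16}=\frac{|z|}8.$$

The number of proposals is at least $M$, and is a sum of independent indicators with mean $|z|/2$. Hence $\mathbb E[M^2]\le|z|/2+|z|^2/4\le3|z|^2/4$. By the Paley–Zygmund inequality, $M\ge|z|/16$ with probability at least $1/192$. We run $O(\log n)$ trials in parallel and output the largest matching found. $\square$
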